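\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\O}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\q}{\mathfrak q}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\wG}{\widetilde G}

\begin{document}

\title[Realisable Galois module classes]{Realisable Galois module classes\\ and the reduced Schur multiplier}
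\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McCulloh asked whether the classes of rings of integers of tame $G$-extensions of a number field $F$ always fill out the Stickelberger subgroup of $\Cl(\O_F[G])$. We show that the answer is negative over every number field. For each prime $p$ such that $F$ contains the $p$-th roots of unity, we give a counterexample in which $G$ is a $p$-group of class two. The obstruction is a reciprocity law which comes from $\overline H_2(G,\Z)\cong \SK_1(\Z_p[G])$, and we use the group logarithm to detect it in the class group.
\end{abstract}

\maketitle

\section{Introduction}

Given a number field $F$ with ring of integers $\O_F$ and a finite group $G$, the set of \emph{realisable classes} is
\[
\R(\O_F[G])=\{(\O_L)\}\subset \Cl(\O_F[G]).
\]
Here $L$ ranges over the tame $G$-Galois algebras over $F$, and $(\O_L)$ is the class of the ring of integers of $L$, which is locally free over $\O_F[G]$ by Noether's theorem. When $G$ is abelian, McCulloh [Mc] proved that $\R(\O_F[G])$ is the kernel of a Stickelberger homomorphism. We denote this kernel by $\St(\O_F[G])$; it is defined for every finite group (see 2.2). In later work McCulloh showed that one always has
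\begin{equation}\label{incl}
\R(\O_F[G])\subset \St(\O_F[G]),
\end{equation}
and he asked whether this inclusion is always an equality (see the introduction to [AM], and [Si]).

The earlier work on non-abelian groups that we know of points towards equality. Byott and Soda\"{\i}gui determined the realisable classes for the tetrahedral group [BS1] and, under a condition on a ray class number, for the dihedral group of order $8$ [BS2]. The most general result is due to Agboola and McCulloh [AM]. It treats groups of odd order, under hypotheses which include the absence of non-trivial $|G|$-th roots of unity in $F$. In this article we answer McCulloh's question by showing that roots of unity give rise to a further obstruction. Since $-1\in F$, this happens over every number field.

We work throughout under the following assumptions.
\medskip

\textbf{Standing Hypotheses.}

(i) $p$ is a prime number and $F$ is a number field which contains a primitive $p$-th root of unity;

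(ii) $w$ is the number of roots of unity of $p$-power order in $F$.
\medskip

For example, we may take $p=2$ and $F$ arbitrary, or $p$ arbitrary and $F=\Q(\zeta_p)$. Our main result is:

\begin{theorem}\label{main}
There is a $p$-group $G$ of nilpotency class two, together with a homomorphism $\lambda$ from $\Cl(\O_F[G])$ to a finite cyclic $p$-group, such that $\lambda$ is trivial on $\R(\O_F[G])$ and non-trivial on $\St(\O_F[G])$. In particular, over every number field there is a finite group for which the inclusion \eqref{incl} is strict.
\end{theorem}

The group $G$, the map $\lambda$ and a class which is not realisable are all given explicitly. The conclusion remains true if only field extensions $L/F$ are allowed, since this can only make the set of realisable classes smaller.

The proof uses two tools from the study of $\SK_1$ of $p$-adic group rings by Oliver [O] and by Chinburg, Pappas and Taylor [CPT]. The first is the class of central extensions
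\begin{equation}\label{ext}
1\to\langle z\rangle\to\wG\to G\to 1
\end{equation}
of finite groups in which $z$ has order $p$ and \emph{no non-trivial power of $z$ is a commutator}. Let $\overline H_2(G,\Z)$ be the quotient of the Schur multiplier by the images of the multipliers of the abelian subgroups. If $z$ lies in $[\wG,\wG]$, then \eqref{ext} determines a surjection $\overline H_2(G,\Z)\to\langle z\rangle$. For a $p$-group, Oliver's theorem identifies $\overline H_2(G,\Z)$ with $\SK_1(\Z_p[G])$ (see [O, Ch.~8] or [CPT, Theorem 1.6]).

Suppose that $q\equiv1\bmod p$ and that $s\in G$ is conjugate to $s^q$, and choose a lift $\tilde s\in\wG$. By the condition on commutators there is a unique $o(s,q)\in\Z/p\Z$ such that
\[
\tilde s\ \text{ is conjugate to }\ \tilde s^{\,q}z^{o(s,q)},
\]
and it does not depend on the lift. Now let $L$ be a tame $G$-Galois algebra over $F$. For a finite place $v$, let $q_v$ be the order of the residue field and let $s_v\in G$ be the generator of inertia, normalised as in 2.1. For a real place $v$, put $q_v=-1$ and let $s_v$ be complex conjugation.

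\begin{theorem}\label{recip}
For every extension \eqref{ext} as above and every tame $G$-Galois algebra over $F$ we have
\[
\sum_v o(s_v,q_v)=0,
\]
where the sum extends over the real places and the finite places prime to $p$.
\end{theorem}

This is a form of the reciprocity law for the Brauer group, and laws of this type are known. They occur in the lifting invariants of Serre [Se1] and of Ellenberg, Venkatesh and Westerland (see [W]), and in the work of Loughran and Santens [LS] on Malle's conjecture. The new point is that, for suitable $G$, the sum in Theorem \ref{recip} is the value of a character of $\Cl(\O_F[G])$.

Constructing such a character requires congruences for the determinants of local units, and these come from the second tool, the group logarithm. The completions of $\O_F$ above $p$ are in general ramified and so carry no lift of Frobenius. We therefore use the logarithm of [CPT] for higher dimensional coefficient rings, and then specialise. This gives:

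\begin{theorem}\label{cong}
Let $G$ be a $p$-group, let $\O$ be the valuation ring of a finite extension of $\Q_p$, and let $\mathfrak a$ be an ideal of $\O$. Suppose that $\chi$ is a virtual character of $G$ with values in $\mathfrak a$ and that $\chi(g^p)=0$ for all $g\in G$. Then
\[
\log\Det_\chi(u)\in\mathfrak a\qquad\text{for all } u\in\O[G]^\times .
\]
\end{theorem}

Theorem \ref{cong} serves when $w>2$. When $w=2$ the logarithm loses a sign that we need, and we use instead a congruence for the quaternion group which goes back, over $\Z_2$, to Martinet [Ma] and Fr\"ohlich [F2].

In the Appendix we deduce the following results, in which $G$ is the group constructed for Theorem \ref{main}.

\begin{corollary}\label{index}
For any $r\geq1$ and any finite group $\Gamma$, the index in $\St(\O_F[G^r\times\Gamma])$ of the subgroup generated by the realisable classes is divisible by $p^r$.
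\end{corollary}

\begin{corollary}\label{overQ}
Let $F=\Q$ and $p=2$. Then $G$ has a quaternion quotient $Q_8$ such that $\St(\Z[G])$ maps onto $\Cl(\Z[Q_8])\cong\Z/2\Z$. Nevertheless, in every tame Galois extension of $\Q$ with group $G$, the corresponding quaternion subfield has a normal integral basis, and its symplectic Artin root number is $+1$.
\end{corollary}

\begin{corollary}\label{maxord}
Let $p=w=2$ and suppose that $F(\sqrt{-1})/F$ is unramified at all finite places, as for $F=\Q(\sqrt3)$. Let $\mathcal M$ be a maximal order containing $\O_F[G]$. Then $\R(\O_F[G])$ and $\St(\O_F[G])$ have different images in $\Cl(\mathcal M)$.
\end{corollary}

We do not decide whether $\R(\O_F[G])$ is always a subgroup. Our results suggest the following amended form of McCulloh's question.

\begin{problem}
Is \eqref{incl} an equality whenever $\overline H_2(G,\Z)=0$?
\end{problem}

\section{General results for realisable classes}

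In this section $G$ is an arbitrary finite group. We fix an algebraic closure $F^c$, an embedding $F^c\to F_v^c$ for each place $v$, and a compatible system of primitive roots of unity $\zeta_k\in F^c$. We write $\Omega_F=\mathrm{Gal}(F^c/F)$, and $\O_v$ for the valuation ring of $F_v$ when $v$ is finite.

\subsection{Class groups and resolvents}
Let $R_G$ be the group of virtual characters of $G$ with values in $F^c$, and let $A_G$ be the subgroup of those with trivial determinant. For a unit $u$ of a group algebra, $\Det_\chi(u)$ is the determinant of $u$ in a representation with character $\chi$, extended to $R_G$ by multiplicativity. Put $U_v=\O_v[G]^\times$ for finite $v$ and $U_v=F_v[G]^\times$ for infinite $v$, and let $J$ denote the group of ideles. Fr\"ohlich's description of the class group [F1, Ch.~I] is
\begin{equation}\label{hom}
\Cl(\O_F[G])\cong\frac{\Hom_{\Omega_F}(R_G,J(F^c))}{\Hom_{\Omega_F}(R_G,F^{c\times})\cdot\Det(\prod_vU_v)} .
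\end{equation}
If $f$ belongs to the numerator and $\chi$ takes values in $F$, then $f(\chi)\in J(F)$.

A $G$-Galois algebra $L$ corresponds to a homomorphism $\pi:\Omega_F\to G$, and its elements may be viewed as functions $a:G\to F^c$. We put
\[
r(a)=\sum_{g\in G}a(g)g^{-1},\qquad (a|\chi)=\Det_\chi(r(a)),
\]
so that $\omega(r(a))=r(a)\pi(\omega)$ for $\omega\in\Omega_F$. Suppose that $L$ is tame. Choose a normal basis generator $b$ of $L$ and, for finite $v$, an $\O_v[G]$-generator $a_v$ of $\O_L\otimes_{\O_F}\O_v$; for infinite $v$ put $a_v=b$. By [F1, Ch.~I], the class $(\O_L)$ is represented by
\begin{equation}\label{rep}
\chi\longmapsto\big((a_v|\chi)\,(b|\chi)^{-1}\big)_v .
\end{equation}
If $\chi\in A_G$ takes values in $F$, then $(b|\chi)\in F^\times$ and $(a_v|\chi)\in F_v^\times$.

\begin{lemma}\label{char}
Let $\chi_1,\dots,\chi_k\in A_G$ take values in $F$. Let $\eta_1,\dots,\eta_k$ be continuous homomorphisms from $J(F)/F^\times$ to a finite abelian group, with local components $\eta_{i,v}$. Suppose that $\sum_i\eta_{i,v}(\Det_{\chi_i}(u))=0$ for all $v$ and all $u\in U_v$. Then $\lambda(f)=\sum_i\eta_i(f(\chi_i))$ defines a homomorphism on $\Cl(\O_F[G])$, and for tame $L$ we have
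\[
\lambda((\O_L))=\sum_v\sum_i\eta_{i,v}((a_v|\chi_i)).
\]
\end{lemma}

\begin{proof}
The map $\lambda$ kills both factors in the denominator of \eqref{hom}. The formula follows from \eqref{rep}, because $\eta_i$ kills $(b|\chi_i)\in F^\times$.
\end{proof}

Let $v$ be a finite place with uniformiser $\varpi$, and let $\Gamma_v$ be the Galois group of the maximal tame extension of $F_v$. By Iwasawa's theorem [NSW, 7.5.3], $\Gamma_v$ is the profinite group with generators $\sigma_v,\phi_v$ and the single relation
\begin{equation}\label{tame}
\phi_v\sigma_v\phi_v^{-1}=\sigma_v^{q_v}.
\end{equation}
Here $\sigma_v$ generates inertia and multiplies $\varpi^{1/k}$ by $\zeta_k$, while $\phi_v$ is a Frobenius element which fixes the $\varpi^{1/k}$. We define $s_v=\pi(\sigma_v)$. By \eqref{tame} it is conjugate to $s_v^{q_v}$.

Suppose that $s\in G$ has order $e$, and that its eigenvalues in a representation with character $\chi$ are the $\zeta_e^{r_i}$, with $0\le r_i<e$. The Stickelberger pairing is defined by $\langle\chi,s\rangle=\sum_ir_i/e$, extended to $R_G$ by linearity. It is an integer precisely when $\det\chi(s)=1$. From [AM, Theorem 7.9], which is recalled in [ABCK, \S4], we have:

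\begin{proposition}\label{res}
Let $L$ be tame and let $v$ be a finite place.

(a) If $L$ is unramified at $v$, then $r(a_v)\in\O_E[G]^\times$ for some finite unramified extension $E$ of $F_v$.

(b) If $\chi\in A_G$ takes values in $F$, then $\ord_v(a_v|\chi)=\langle\chi,s_v\rangle$.
\end{proposition}

\subsection{The Stickelberger subgroup}
Let $C_G$ be the set of conjugacy classes of $G$. We write $C_G(-1)$ for this set when $\Omega_F$ acts on it through the inverse of the cyclotomic character. The map
\[
\Theta:A_G\to\Z[C_G(-1)],\qquad\Theta(\chi)=\sum_{C\in C_G}\langle\chi,C\rangle\,C
\]
is $\Omega_F$-equivariant, and so it has a transpose
\[
\Theta^t:\Hom_{\Omega_F}(\Z[C_G(-1)],J(F^c))\to\Hom_{\Omega_F}(A_G,J(F^c)).
\]
A class belongs to $\St(\O_F[G])$ if it has a representative $f$ in \eqref{hom} whose restriction to $A_G$ lies in the image of $\Theta^t$, up to a global function and a product of local resolvents of unramified algebras. The classes that we use need neither of these correcting factors.

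\begin{lemma}\label{class}
Let $c\in[G,G]$ have order dividing $w$, and let $\q$ be a prime of $F$ which does not divide $|G|$. View a uniformiser $\varpi$ at $\q$ as an idele whose other components are $1$. Then
\[
f(\chi)=\varpi^{\langle\chi,c\rangle}\qquad(\chi\in R_G)
\]
represents a class $\cl(\q,c)$ in $\St(\O_F[G])$.
\end{lemma}

\begin{proof}
The exponents are integers because $c\in[G,G]$. The eigenvalues of $c$ in any representation lie in $F$, so $\langle\chi,c\rangle$ is constant on the $\Omega_F$-orbit of $\chi$, and $f$ is equivariant. Since $\zeta_w\in F$, the conjugacy class of $c$ is a fixed point of $C_G(-1)$. Hence there is an equivariant map on $\Z[C_G(-1)]$ which sends this class to $\varpi$ and all the other classes to $1$. Its image under $\Theta^t$ is the restriction of $f$ to $A_G$.
\end{proof}

\subsection{Proof of Theorem \ref{recip}}
We identify $\langle z\rangle$ with $\mu_p$ by sending $z$ to $\zeta_p\in F$. Let $\alpha\in H^2(F,\mu_p)\subset\mathrm{Br}(F)$ be the pull-back along $\pi$ of the class of \eqref{ext}. The local invariants of $\alpha$ have sum zero. It therefore suffices to show that $\inv_v(\alpha)=\epsilon\,o(s_v,q_v)/p$ at the places in the statement, with a sign $\epsilon$ independent of $v$, and that $\inv_v(\alpha)=0$ at the other places.

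There is nothing to prove at a complex place. If $v$ is real, then $p=2$ and $\tilde s_v^{\,2}=z^{o(s_v,-1)}$. The class $\alpha$ is trivial at $v$ precisely when $\tilde s_v^{\,2}=1$, as required.

If $v$ is finite, then by tameness the localisation of $\alpha$ is inflated from $H^2(\Gamma_v,\mu_p)$. For $v\mid p$ this group is zero, since a Sylow pro-$p$ subgroup of $\Gamma_v$ is isomorphic to $\Z_p$.

Suppose finally that $v\nmid p$, so that $q_v\equiv1\bmod p$. In any central extension of $\Gamma_v$ by $\mu_p$, lifts of the generators satisfy
\[
\tilde\phi_v\tilde\sigma_v\tilde\phi_v^{-1}=\tilde\sigma_v^{q_v}\zeta_p^{\,o}.
\]
The exponent $o$ is independent of the lifts and additive in the class of the extension. By \eqref{tame} it vanishes only if the extension splits. Thus $o$ defines an injective homomorphism $H^2(\Gamma_v,\mu_p)\to\Z/p\Z$, whose value on our class is $o(s_v,q_v)$.

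Now take the cup product of the Kummer class of $\varpi$ with the unramified character $\phi_v\mapsto1\in\Z/p\Z$. It is the class of the pull-back of the group of upper unitriangular $3\times3$ matrices over $\Z/p\Z$, and so it has $o=\pm1$. Its local invariant is $\pm1/p$ by [Se2, Ch.~XIV, \S1]. Both signs depend only on conventions, and not on $v$. Since this cup product generates $H^2(\Gamma_v,\mu_p)$, the theorem follows. \qed

\section{$p$-groups}

\subsection{The group logarithm}
In this subsection $G$ is any $p$-group, and we prove Theorem \ref{cong}. Let $W$ be the valuation ring of the maximal unramified subfield of $\O[1/p]$. Put $S=W[[t]]$, with the lift of Frobenius $\mathrm{Fr}$ for which $\mathrm{Fr}(t)=t^p$. Let $I$ be the augmentation ideal of $S[G]$. Let $\varphi$ be the linear map which sends a group element to its conjugacy class, and let $\Psi$ be the $\mathrm{Fr}$-semilinear map which sends the class of $g$ to the class of $g^p$.

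For $y\in1+I$ the series $\log y$ converges in $S[G][1/p]$. The integrality theorem for the group logarithm [CPT, Theorem 3.3] states that
\begin{equation}\label{log}
(p-\Psi)\,\varphi(\log y)\in pS[C_G].
\end{equation}

Let $u\in\O[G]^\times$. Since $\chi(1)=0$, we may divide $u$ by its augmentation without changing $\Det_\chi(u)$. Sending $t$ to a uniformiser gives a surjection $\mathrm{sp}:S\to\O$, and so we may lift $u$ to some $y\in1+I$. We apply to \eqref{log} the map
\[
\sum_Cb_C\,C\longmapsto\sum_C\mathrm{sp}(b_C)\chi(C).
\]
It sends $pS[C_G]$ into $p\mathfrak a$. It kills the image of $\Psi$, because $\chi$ vanishes on $p$-th powers. It sends $\varphi(\log y)$ to $\chi(\log u)=\log\Det_\chi(u)$. Hence $p\log\Det_\chi(u)\in p\mathfrak a$, which proves Theorem \ref{cong}. \qed

\subsection{The groups $\wG$, $G$ and $P$}\label{groups}
We set
\[
n=\begin{cases}p&\text{if $p$ is odd,}\\4&\text{if $p=2$,}\end{cases}\qquad m=pw,\qquad M=nw .
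\]
Note that $m$ divides both $M$ and $\binom{M^2}{2}$. Let $V=(\Z/M^2\Z)^4$, with basis $e_1,\dots,e_4$, and let $D=\bigwedge^2(V/mV)$. Define $\wG$ to be the set $V\times D$ with multiplication
\[
(\mathbf a,h)(\mathbf b,h')=(\mathbf a+\mathbf b,\ h+h'+\beta(\mathbf a,\mathbf b)),\qquad
\beta(\mathbf a,\mathbf b)=\sum_{i<j}a_ib_j\,e_i\wedge e_j .
\]
Writing $[g,g']=gg'g^{-1}g'^{-1}$, we find
\begin{equation}\label{rules}
[(\mathbf a,h),(\mathbf b,h')]=(0,\mathbf a\wedge\mathbf b),\qquad
(\mathbf a,h)^k=\big(k\mathbf a,\ kh+\tbinom k2\beta(\mathbf a,\mathbf a)\big).
\end{equation}
Thus $\wG$ has class two, its commutator subgroup is $D$, and its abelianisation is $V$. Its exponent divides $M^2$, and its $M$-th powers are central.

The elements $x_i=(e_i,0)$ generate $\wG$. They satisfy $x_i^{M^2}=1$, and the $[x_i,x_j]$ are central and killed by $m$. These are defining relations, since the group which they present has order at most $|V||D|$. We now put
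\[
c=[x_1,x_2][x_3,x_4],\qquad z=c^w,\qquad G=\wG/\langle z\rangle .
\]
Then $z$ is central of order $p$. The image of $c$ in $G$, which we also call $c$, has order $w$ and lies in $[G,G]$. Relations of this shape appear in the work of Saltman [Sa] and Bogomolov [Bo] on Noether's problem.

We also need a small quotient $P$ of $G$, generated by two elements $x,y$ whose commutator $\gamma=[x,y]$ is central.

(a) If $w>2$, then $P$ is the Heisenberg group of order $n^3$, in which $x$, $y$ and $\gamma$ have order $n$.

(b) If $w=2$, then $P$ is the quaternion group $Q_8$, and $\gamma$ has order $2$.

\noindent In both cases the exponent of $P$ divides $M$ and the order of $\gamma$ divides $w$. Hence the assignment $x_1\mapsto x$, $x_2\mapsto y$, $x_3\mapsto1$, $x_4\mapsto1$ defines a surjection $G\to P$. It sends $h\in D$ to $\gamma^j$, where $j$ is the coefficient of $e_1\wedge e_2$ in $h$. In particular it sends $c$ to $\gamma$. We view characters of $P$ as characters of $G$.

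\subsection{Commutators and the symbols $o(s,q)$}

\begin{lemma}
No non-trivial power of $z$ is a commutator in $\wG$.
\end{lemma}

\begin{proof}
Put $\kappa=e_1\wedge e_2+e_3\wedge e_4$, and suppose that $\mathbf a\wedge\mathbf b=kw\kappa$ in $D$ with $p\nmid k$. By moving a power of $p$ from $\mathbf a$ to $\mathbf b$, we may assume that $\mathbf a\not\equiv0\bmod p$. Taking the exterior product with $\mathbf a$ gives $kw\,\mathbf a\wedge\kappa=0$ in $\bigwedge^3(V/mV)$, so that $\mathbf a\wedge\kappa\equiv0\bmod p$. This is impossible, because the four coordinates of $\mathbf a\wedge\kappa$ are those of $\mathbf a$.
\end{proof}

Theorem \ref{recip} therefore applies to $\wG\to G$. As $z\in[\wG,\wG]$, we also see that $\SK_1(\Z_p[G])\neq1$. The next result shows that the symbols $o(s,q)$ can be read off in $P$.

\begin{proposition}\label{symbol}
Let $q\equiv1\bmod w$ be an integer, and let $s\in G$ be conjugate to $s^q$.

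(a) If $q\equiv1\bmod M$, then $o(s,q)=0$.

(b) If $q\not\equiv1\bmod M$, then the image of $s$ in $P$ is a power $\gamma^j$, and
\[
o(s,q)\equiv-j\,\frac{q-1}{w}\bmod p .
\]
\end{proposition}

\begin{proof}
Write $o=o(s,q)$, and choose $g\in\wG$ with $g\tilde sg^{-1}=\tilde s^{\,q}z^o$. The image of $\tilde s$ in $V$ is killed by $q-1$. So, with $d=\gcd(M^2,q-1)$, we can write
\[
\tilde s=t^{M^2/d}h,\qquad t\in\wG,\ h\in D .
\]
Since $h$ is central and the exponent of $\wG$ divides $M^2$, we have $\tilde s^{\,q-1}=h^{q-1}$. Therefore
\begin{equation}\label{key}
[g,\tilde s]=h^{q-1}z^o .
\end{equation}

In case (a) we have $h^{q-1}=1$. Then $z^o$ is a commutator, and so $o=0$.

In case (b) the $p$-power $d$ divides $M$, so $t^{M^2/d}$ is an $M$-th power. It is thus central in $\wG$ and has trivial image in $P$. Hence $s$ maps to $\gamma^j$, where $j$ is the coefficient of $e_1\wedge e_2$ in $h$, and the left-hand side of \eqref{key} is trivial. Comparing coefficients of $e_1\wedge e_2$ in \eqref{key} gives $j(q-1)+wo\equiv0\bmod pw$.
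\end{proof}

\section{Proof of Theorem \ref{main}}

Let $G$ and $P$ be as in \ref{groups}. Since $G$ is a $p$-group, a tame $G$-Galois algebra is unramified above $p$. We have $q_v\equiv1\bmod w$ at every finite place $v\nmid p$. Real places occur only when $w=2$, and there the same congruence holds.

By the definition of $w$, the extension $F(\zeta_{pw})/F$ is non-trivial. So infinitely many primes $\q\nmid p$ do not split completely in it, that is, satisfy
\begin{equation}\label{prime}
q_\q\not\equiv1\bmod pw .
\end{equation}
We fix such a prime. By Lemma \ref{class}, the class $\cl(\q,c)$ lies in $\St(\O_F[G])$. We shall construct a homomorphism $\lambda$ which is trivial on all realisable classes and whose value on $\cl(\q,c)$ has order $p$.

\subsection{The case $w>2$}
Here $\zeta_n\in F$, and $F$ has no real places. Let $\xi$ be the irreducible character of $P$ of degree $n$ on which $\gamma$ acts by $\zeta_n$. It vanishes outside $\langle\gamma\rangle$, and $\xi(\gamma^j)=n\zeta_n^j$. We put
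\[
\chi=\xi-\overline\xi .
\]

\begin{lemma}\label{chi}
(a) $\chi$ belongs to $A_G$ and takes values in $n(\zeta_n-\zeta_n^{-1})\Z[\zeta_n]$.

(b) $\chi(g^p)=0$ for all $g\in G$.

(c) If $s\in G$ has image $\gamma^j$ in $P$, then $\langle\chi,s\rangle\equiv2j\bmod n$.
\end{lemma}

\begin{proof}
(a) The restrictions of $\xi$ to $\langle x\rangle$ and $\langle y\rangle$ are regular characters. So $\det\xi$ has order at most $2$, and $\det\chi=(\det\xi)^2=1$. The assertion about values follows from $\chi(\gamma^j)=n(\zeta_n^j-\zeta_n^{-j})$.

(b) If $p$ is odd, then $P$ has exponent $p$ and $\chi(1)=0$. If $p=2$, then $(x^ay^b\gamma^k)^2=x^{2a}y^{2b}\gamma^{2k-ab}$. This lies in $\langle\gamma\rangle$ only if $a$ and $b$ are even. It is then an even power of $\gamma$, on which $\chi$ vanishes.

(c) The element $\gamma^j$ acts as the scalar $\zeta_n^j$ in dimension $n$. So $\langle\xi,s\rangle\equiv j$ and $\langle\overline\xi,s\rangle\equiv-j$ modulo $n$.
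\end{proof}

Let $\log$ denote the $p$-adic logarithm with $\log p=0$. Define $\eta:J(F)\to\Z_p/M\Z_p$ by
\[
\eta((y_v)_v)=\sum_{v\nmid p\infty}\ord_v(y_v)\log q_v-\sum_{v\mid p}\log\Nm_{F_v/\Q_p}(y_v).
\]
It is trivial on $F^\times$ by the product formula.

\begin{lemma}\label{atp}
Let $v\mid p$, let $E/F_v$ be a finite extension, and let $u\in\O_E[G]^\times$ be such that $\Det_\chi(u)\in F_v$. Then $\eta_v(\Det_\chi(u))=0$.
\end{lemma}

\begin{proof}
The numbers $\zeta_n-\zeta_n^{-1}$ and $\zeta_p-1$ have the same $p$-adic valuation. By Theorem \ref{cong} and Lemma \ref{chi},
\[
\log\Det_\chi(u)\in n(\zeta_p-1)\O_E\cap F_v=n(\zeta_p-1)\O_v .
\]
The different of $\Q_p(\zeta_w)$ over $\Q_p$ is generated by $w/(\zeta_p-1)$, and $\zeta_w\in F_v$. Hence $\Tr_{F_v/\Q_p}$ maps $(\zeta_p-1)\O_v$ into $w\Z_p$. It follows that
\[
\log\Nm_{F_v/\Q_p}\Det_\chi(u)=\Tr_{F_v/\Q_p}\log\Det_\chi(u)\in nw\Z_p=M\Z_p .\qedhere
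\]
\end{proof}

At the remaining places $\eta_v$ clearly kills $\Det_\chi(U_v)$. So by Lemma \ref{char} the rule $\lambda(f)=\eta(f(\chi))$ defines a homomorphism
\[
\lambda:\Cl(\O_F[G])\to\Z_p/M\Z_p .
\]

Let $L$ be a tame $G$-Galois algebra. By Proposition \ref{res}(a) and Lemma \ref{atp}, the places above $p$ contribute nothing to $\lambda((\O_L))$. Proposition \ref{res}(b) then gives
\[
\lambda((\O_L))=\sum_{v\nmid p\infty}\langle\chi,s_v\rangle\log q_v .
\]
We claim that each term satisfies
\begin{equation}\label{term}
\langle\chi,s_v\rangle\log q_v\equiv-2w\,o(s_v,q_v)\bmod M .
\end{equation}
The right-hand side is well defined because $M$ divides $2pw$. If $q_v\equiv1\bmod M$, both sides vanish by Proposition \ref{symbol}(a). Otherwise $s_v$ maps to some $\gamma^j$, by Proposition \ref{symbol}(b). Since $q_v\equiv1\bmod w$ and $w>2$, we have $\log q_v\in w\Z_p$ and $\log q_v\equiv q_v-1\bmod pw$. Using Lemma \ref{chi}(c) and then Proposition \ref{symbol}(b), we obtain
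\[
\langle\chi,s_v\rangle\log q_v\equiv2j\log q_v\equiv2j(q_v-1)\equiv-2w\,o(s_v,q_v)\bmod M .
\]
This proves \eqref{term}, and Theorem \ref{recip} now shows that $\lambda((\O_L))=0$.

On the other hand, $c$ maps to $\gamma$, and so in the same way
\[
\lambda(\cl(\q,c))=\langle\chi,c\rangle\log q_\q\equiv2(q_\q-1)\bmod M .
\]
By \eqref{prime} this element has order $p$; recall that $M=pw$ for odd $p$ and that $M=4w$ for $p=2$. This proves Theorem \ref{main} when $w>2$.

\subsection{The case $w=2$}
Now $p=2$, $M=8$ and $P=Q_8$. Let $\xi$ be the irreducible character of $P$ of degree $2$, and let $\rho$ be the sum of its four abelian characters. We put
\[
\chi_1=\xi-2,\qquad\chi_2=\rho-4 .
\]
Both are rational valued and belong to $A_G$. If $s\in G$ has image $\gamma^j$ in $P$, then
\begin{equation}\label{pair}
\langle\chi_1,s\rangle\equiv j\bmod2,\qquad\langle\chi_2,s\rangle=0 .
\end{equation}
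We write $(\ ,\ )_v$ for the quadratic Hilbert symbol of $F_v$.

\begin{lemma}\label{at2}
Let $v\mid2$, let $E/F_v$ be a finite extension, and let $u\in\O_E[G]^\times$ be such that $\Det_{\chi_1}(u)$ and $\Det_{\chi_2}(u)$ lie in $F_v$. Then
\[
(-1,\Det_{\chi_1}(u))_v\,(2,\Det_{\chi_2}(u))_v=1 .
\]
\end{lemma}

\begin{proof}
Let $t_1+t_2x+t_3y+t_4xy$ be the image of $u$ in $\O_E[P/\langle\gamma\rangle]$. Put
\[
\varepsilon=\sum t_i,\qquad\Sigma=\sum t_i^2,\qquad\delta=\sum_{i<j}t_it_j .
\]
Then $\varepsilon$ is a unit and $\varepsilon^2=\Sigma+2\delta$. The four coordinates of the image of $u$ in the quaternion algebra are congruent to the $t_i$ modulo $2$. So $\Det_\xi(u)\equiv\Sigma\bmod4$, and
\[
\Det_{\chi_1}(u)\equiv1-2\delta/\varepsilon^2\bmod4\O_E .
\]
Multiplying together the values of the four abelian characters gives
\begin{align*}
\Det_\rho(u)&=(t_1^2+t_2^2-t_3^2-t_4^2)^2-4(t_1t_2-t_3t_4)^2\\
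&=\Sigma^2-4(t_1^2+t_2^2)(t_3^2+t_4^2)-4(t_1t_2-t_3t_4)^2\\
&\equiv\Sigma^2-4\delta^2=\varepsilon^2(\varepsilon^2-4\delta)\bmod8\O_E .
\end{align*}
Hence $\Det_{\chi_2}(u)\equiv1-4\delta/\varepsilon^2\bmod8\O_E$. We may therefore write
\[
\Det_{\chi_1}(u)=1+2y_1,\qquad\Det_{\chi_2}(u)=1+4y_2,
\]
with $y_1,y_2\in\O_v$ and $y_1\equiv y_2\bmod2\O_v$.

For $a\in\Q_2^\times$, the symbol $(a,\,\cdot\,)_v$ is the Hilbert symbol of $\Q_2$ composed with $\Nm=\Nm_{F_v/\Q_2}$. Writing $\Tr=\Tr_{F_v/\Q_2}$, we have
\[
\Nm(1+2y_1)\equiv1+2\Tr(y_1)\bmod4,\qquad\Nm(1+4y_2)\equiv1+4\Tr(y_2)\bmod8 .
\]
The two symbols are thus $(-1)^{\Tr(y_1)}$ and $(-1)^{\Tr(y_2)}$, and these are equal.
\end{proof}

We now define
\[
\lambda(f)=\prod_v(-1,f(\chi_1)_v)_v\,(2,f(\chi_2)_v)_v\in\{\pm1\},
\]
and check the hypotheses of Lemma \ref{char}. The two characters of $J(F)$ are trivial on $F^\times$ by Hilbert reciprocity. At odd finite places they are trivial on units, and above $2$ we have Lemma \ref{at2}. At a real place $(2,\,\cdot\,)_v$ is trivial, and $\Det_{\chi_1}(U_v)$ consists of positive numbers, because reduced norms from the Hamilton quaternions $\mathbb H$ are positive. So $\lambda$ is a homomorphism on $\Cl(\O_F[G])$.

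Let $L$ be a tame $G$-Galois algebra, and let
\[
\lambda_v=(-1,(a_v|\chi_1))_v\,(2,(a_v|\chi_2))_v
\]
be the contribution of $v$ to $\lambda((\O_L))$. It is trivial at complex places. It is also trivial above $2$, by Proposition \ref{res}(a) and Lemma \ref{at2}. At all other places we claim that
\begin{equation}\label{term2}
(-1,(a_v|\chi_1))_v=(-1)^{o(s_v,q_v)},\qquad(2,(a_v|\chi_2))_v=1 .
\end{equation}

Suppose first that $v$ is finite and $q_v\equiv1\bmod8$. Then $-1$ and $2$ are squares in $F_v$, and \eqref{term2} follows from Proposition \ref{symbol}(a).

Suppose next that $v$ is finite and odd, with $q_v\not\equiv1\bmod8$. Then $s_v$ maps to some $\gamma^j$. By Proposition \ref{res}(b) and \eqref{pair}, the resolvent $(a_v|\chi_2)$ is a unit, and $\ord_v(a_v|\chi_1)\equiv j\bmod2$. So the second symbol is trivial and the first is $(-1)^{j(q_v-1)/2}$. This gives \eqref{term2} by Proposition \ref{symbol}(b).

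Suppose finally that $v$ is real. By Proposition \ref{symbol}(b) with $q=-1$, the element $s_v$ maps to some $\gamma^j$, and $o(s_v,-1)\equiv j\bmod2$. Complex conjugation multiplies $r(a_v)$ by $s_v$. So the augmentation of $r(a_v)$ is real, and the image of $r(a_v)$ in $\mathbb H\otimes_{\mathbb R}\mathbb C$ lies in $(\sqrt{-1})^j\,\mathbb H$. Hence $(a_v|\chi_1)$ has sign $(-1)^j$, and \eqref{term2} holds again.

Theorem \ref{recip} now gives $\lambda((\O_L))=1$. On the other hand, \eqref{prime} says that $q_\q\equiv3\bmod4$, and so by \eqref{pair}
\[
\lambda(\cl(\q,c))=(-1,\varpi)_\q=-1 .
\]
This completes the proof of Theorem \ref{main}. \qed
\medskip

\noindent\textbf{Remark.} No local condition can exclude the class $\cl(\q,c)$. Its representative in Lemma \ref{class} is the resolvent of a family of tame local algebras: at $\q$ we take the algebra induced from $F_\q(\varpi^{1/w})$ with $s_\q=c$, and at every other place we take the split algebra. The image of this family in $G^{\mathrm{ab}}$ is trivial, so it satisfies all the conditions imposed by abelian class field theory. It fails Theorem \ref{recip}, because $o(c,q_\q)\neq0$. The homomorphism $\lambda$ shows that no other choice of ramified primes can produce the same class.

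\section{Appendix: Proofs of the corollaries}

\subsection{Proof of Corollary \ref{index}}
For $1\le i\le r$, let $\lambda_i$ be the composite of $\lambda$ with the map on class groups induced by the $i$-th projection $G^r\times\Gamma\to G$. In \eqref{hom} this map is given by evaluating on inflated characters. It sends the class of a tame ring of integers to the class of the ring of integers of the corresponding subalgebra. So each $\lambda_i$ is trivial on realisable classes.

Choose $\q$ satisfying \eqref{prime} and prime to $|\Gamma|$, and let $c_k$ be the element $c$ placed in the $k$-th factor. By Lemma \ref{class}, the class $\cl(\q,c_k)$ lies in $\St(\O_F[G^r\times\Gamma])$. Its image under $\lambda_i$ has order $p$ if $i=k$, and is trivial otherwise. Hence the image of the Stickelberger subgroup under $(\lambda_1,\dots,\lambda_r)$ has order divisible by $p^r$. \qed

\subsection{Proof of Corollary \ref{overQ}}
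The characters $\chi_1$ and $\chi_2$ are inflated from $P=Q_8$, and the verification in 4.2 applies equally to $P$. So $\lambda$ factors through $\Cl(\Z[Q_8])$. This group has order $2$, and a locally free $\Z[Q_8]$-module of rank one with trivial class is free [Ma]. Since $\lambda(\cl(\q,c))=-1$, the map $\lambda$ induces an isomorphism $\Cl(\Z[Q_8])\cong\{\pm1\}$, and $\St(\Z[G])$ maps onto this group.

Since $\lambda$ is trivial on realisable classes, the quaternion subfield of any tame $G$-extension of $\Q$ has a normal integral basis. By Fr\"ohlich's theorem [F2], this is equivalent to its symplectic root number being $+1$. \qed

\subsection{Proof of Corollary \ref{maxord}}
Put $\lambda'(f)=\prod_v(-1,f(\chi_1)_v)_v$. By hypothesis $(-1,\,\cdot\,)_v$ is trivial on units at every finite place. The group $\Cl(\mathcal M)$ is obtained from \eqref{hom} by replacing $U_v$ with $\mathcal M_v^\times$ at the finite places, and the determinants of elements of $\mathcal M_v^\times$ are units. Hence $\lambda'$ is defined on $\Cl(\mathcal M)$.

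For tame $L$, the resolvents $(a_v|\chi_1)$ above $2$ are units by Proposition \ref{res}(a). So \eqref{term2} and Theorem \ref{recip} give $\lambda'((\O_L))=1$, whereas $\lambda'(\cl(\q,c))=-1$. \qed

\end{document}
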